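# Birch's theorem over function fields at the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n-1}$ be a smooth complete intersection of $R$ hypersurfaces of degree $d$ over a global function field of large characteristic. If $n>2dR$, we prove the Manin–Peyre asymptotic formula, the Hasse principle and weak approximation for $X$. For arbitrary smooth hypersurfaces the best previous bound on $n$ was quadratic in $d$, and our asymptotic formula is false for $n=2d$. Over $\mathbb C$, in the same range, all spaces of rational curves on $X$ are irreducible of the expected dimension. The new ingredient is an inequality for the singular loci of the forms obtained by substituting polynomials into a system of forms.

## 1. Introduction

Farb and Wolfson [FW] show that the space of based maps $\mathbb P^1\to\mathbb P^{n-1}$ of degree $e$ has $q^{ne}(1-q^{1-n})$ points over $\mathbb F_q$. They match this count with the cohomology of the space, in the spirit of Segal [Se]. The central problem in this subject is to treat targets defined by nonlinear equations. The expected point count is the Manin–Peyre conjecture over function fields [Pe]; see [DLTT] for its relation to topology. We prove it for complete intersections of type $(d,\dots,d)$ once the number of variables exceeds twice the total degree.

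### 1.1. Results

Let $K=\mathbb F_q(C)$, where $C$ is a smooth projective geometrically connected curve of genus $g$ in characteristic $p$. Let $\mathbf A$ be the adele ring, with $\operatorname{vol}(\mathbf A/K)=1$. For a divisor $Z$ put $\mathcal O(Z)=\{a\in\mathbf A: v(a)\ge -Z_v\text{ for all }v\}$, and put $\mathcal O=\mathcal O(0)$.

Let $F=(F_1,\dots,F_R)$ be forms of degree $d\ge2$ in $n$ variables over $K$. Let $\sigma$ be the dimension of the locus in $\overline K^n$ where the Jacobian of $F$ has rank less than $R$. Call $F$ *smooth* if this locus contains no nonzero zero of $F$. For a compact open set $\Omega\subset\mathbf A^n$ and an idele $t$, define

$$N_\Omega(t)=\#\{x\in K^n\cap t\Omega:F(x)=0\},\qquad 
\mathfrak S(\Omega)=\lim_Z\frac{\operatorname{vol}\{y\in\Omega:F(y)\in\mathcal O(-Z)^R\}}{\operatorname{vol}(\mathcal O(-Z))^R}.$$

The limit runs over effective divisors ordered by inclusion. It is the usual product of local densities.

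**Theorem A.** *There is $p_0=p_0(n,d,R)$ with the following property. Suppose that $p\ge p_0$, and that either*

1. *$F$ is smooth and $n>2dR$, or*
2. *$n-\sigma>2dR$.*

*Then there is $\eta>0$ such that, for every $\Omega$, the limit $\mathfrak S(\Omega)$ exists and*

$$N_\Omega(t)=\mathfrak S(\Omega)\,|t|^{n-dR}+O_{K,F,\Omega}\big(|t|^{n-dR-\eta}\big)\qquad(|t|\ge1).\tag{1}$$

The field $K$ is fixed in (1), and $p_0$ does not depend on $q$, $C$ or $F$.

**Corollary B.** *In case 1 of Theorem A, let $X\subset\mathbb P^{n-1}_K$ be defined by $F$.*

1. *$X$ satisfies the Hasse principle and weak approximation.*
2. *Let $H$ be the standard height, $h_K$ the class number and $\zeta_K$ the zeta function. Then*
$$\#\{x\in X(K):H(x)=q^e\}=q^{(n-dR)e}\left(\frac{h_K\,\mathfrak S(\mathcal O^n)}{(q-1)\,\zeta_K(n-dR)}+O(q^{-\eta e})\right).$$
3. *If $X$ is defined over $\mathbb F_q$ and $x\in X(\mathbb F_q)$, the number of degree $e$ maps $(\mathbb P^1,\infty)\to(X,x)$ over $\mathbb F_q$ is*
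$$q^{(n-dR)e}\left(\prod_{v\in|\mathbb A^1|}(1-q_v^{-1})\frac{\#X(\mathbb F_{q_v})}{q_v^{\dim X}}+O(q^{-\eta e})\right),\qquad q_v=q^{\deg v}.$$

For a projective space, the main term in part 3 is the formula of Farb and Wolfson. For hypersurfaces the condition on $p$ can be made mild.

**Theorem C.** *There is $q_0(d)$ such that (1) and Corollary B hold for every smooth hypersurface of degree $d$ when $q\ge q_0(d)$ and either*

1. *$n>2d$ and $p>2d^2$, or*
2. *$n>4d+4$ and $p>d$.*

**Theorem D.** *Let $X\subset\mathbb P^{n-1}_{\mathbb C}$ be any smooth complete intersection of $R$ hypersurfaces of degree $d$, with $n>2dR$. For every $e\ge1$, the space $\operatorname{Mor}_e(\mathbb P^1,X)$ is irreducible of dimension $(n-dR)e+\dim X$.*

Theorem E in §8 extends the Browning–Sawin description of the stable cohomology of spaces of curves on affine hypersurfaces from $n>2^d(d-1)$ to $n>2d$.

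**Sharpness.** Let $d\ge3$, $n=2d$ and $F=\sum_{i=1}^d(x_i^d-y_i^d)$. Fix a place $v$, and define $\Omega_j\subset\mathcal O^n$ by $x\equiv y\bmod\pi_v^j$. The solutions with $x=y$ give $N_{\Omega_j}(t)\ge q^{d(1-g)}|t|^{n-d}$. But $\mathfrak S(\Omega_j)\to0$, because $\{x=y\}$ is a null set for the $v$-adic density on $F=0$. So (1) fails for large $j$.

Theorem D fails for $R=1$ and $n=2d-2$. In that case the Fermat hypersurface contains a $\mathbb P^{d-2}$, which carries too many curves when $e$ is large.

### 1.2. Previous results

- Birch [Bi] proved the asymptotic formula over $\mathbb Q$ for $n-\sigma>R(R+1)(d-1)2^{d-1}$. Lee [Le] proved the analogue over $\mathbb F_q(z)$ for $p>d$. Hase-Liu [HL1] extended the method to curves of higher genus. Over $\mathbb Q$, Rydin Myerson [RM] obtained $n>d2^dR+R$ for suitably general systems.
- Following an idea of Pugin [Pu], Sawin [Sa] estimated minor arcs by Katz's theorem on singular exponential sums. For large $p$ and $q$ he treated Fermat hypersurfaces in about $4d$ variables. He identified the dimension of a certain singular locus as the obstacle for other forms.
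- Hase-Liu [HL2] treated all smooth hypersurfaces over $\mathbb F_q(z)$ with quadratically many variables in $d$, for $p>d$ and large $q$. In [HL3] he reached $n>2d$ in Waring's problem, using the diagonal shape of the form. To my knowledge these are the best previous results.
- For $n>Rd^2$, rational points exist by the Tsen–Lang theorem. For cubic hypersurfaces and intersections of two quadrics, Tian [Ti] proved the Hasse principle with fewer variables than we need.
- For a *general* hypersurface, Theorem D is due to Harris–Roth–Starr [HRS] for $n>2d$ and to Riedl–Yang [RY] for $n\ge d+3$. For *every* smooth hypersurface it was known for cubics [CS]. In higher degree it came from the circle method, starting with Browning–Vishe [BV], and was subject to that method's bounds on $n$.

We do not treat small $q$ or forms of unequal degrees, and we do not prove the conjectured comparison with double loop spaces.

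### 1.3. Method

A frequency $\alpha$ in the circle method defines a form $\alpha\circ F$ on a space of tuples of polynomials. If the singular locus of this form has codimension $j$, Katz's theorem saves a factor $q^{-j/2}$.

For smooth $F$, we show that the frequencies with codimension at most $j$ form a variety of dimension at most about $(dR/n)j$. The sum over $j$ then converges when $n>2dR$. The proof uses no equations for the singular locus. It takes an arbitrary variety of frequencies and degenerates it at a general point of the curve until the form splits as a direct sum.

The use of Katz's theorem comes from [Pu, Sa], and the description of major arcs by divisors follows [HL1, Sa]. Frequencies are also counted according to codimension in [HL3], in the diagonal case.

## 2. Rank

In §§2–4 the field $k$ is algebraically closed, of characteristic $0$ or $p>d$.

For a form $G$ of degree $d$ on a vector space $V$, let $\operatorname{Sing}G=\{\nabla G=0\}$. The *rank* $\operatorname{rk}G$ is the codimension of this cone in $V$. We use three facts.

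- **(R1)** The condition $\operatorname{rk}G\le j$ is closed, since the projectivized singular loci form a proper family.
- **(R2)** Restriction to a subspace $U$ does not increase rank. Indeed $U\cap\operatorname{Sing}G\subset\operatorname{Sing}(G|_U)$, and the left side has dimension at least $\dim U-\operatorname{rk}G$.
- **(R3)** Rank is unchanged by pullback along a linear surjection, and is additive for sums of forms in disjoint variables.

Let $\Phi:V\to W$ be a homogeneous polynomial map of degree $d$. For $\alpha\in W^*$ put $\operatorname{rk}\alpha=\operatorname{rk}(\alpha\circ\Phi)$. For an irreducible closed set $A\subset W^*$, let $\operatorname{rk}A$ be the largest rank on $A$. By (R1) this is the generic rank. Define

$$\lambda(\Phi)=\min_{\dim A>0}\frac{\operatorname{rk}A}{\dim A}.$$

For $\lambda>0$, the inequality $\lambda(\Phi)\ge\lambda$ says that $\dim\{\operatorname{rk}\alpha\le j\}\le j/\lambda$ for all $j$. Hence $\lambda(\Phi)$ is a constructible function of the coefficients of $\Phi$, defined over $\mathbb Z$. If $\lambda(\Phi)>0$, every nonzero $\alpha$ has positive rank.

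We regard a system $F$ over $k$ as a map $k^n\to k^R$.

**Lemma 2.1.** *We have $\lambda(F)\ge(n-\sigma)/R$. If $F$ is smooth, $n\ge R$ and $\operatorname{char}k=0$, then $\lambda(F)\ge n/R$.*

*Proof.* For $c\ne0$ the Jacobian drops rank on $\operatorname{Sing}(c\cdot F)$, so $\operatorname{rk}c\ge n-\sigma$. This gives the first claim.

For the second, let $B\subset k^R$ be irreducible of dimension $b\ge1$, and put $s=n-\operatorname{rk}B$. Choose a component $Y$ of $\{(c,x):c\in B,\ x\in\operatorname{Sing}(c\cdot F)\}$ that dominates $B$ with general fibres of dimension $s$.

By Euler's identity, $c\cdot F(x)=0$ on $Y$. Differentiating gives $\dot c\cdot F(x)=0$ for every tangent vector $(\dot c,\dot x)$ to $Y$. By generic smoothness, for general $c$ the map $F$ sends the fibre $Y_c$ into $(T_cB)^\perp$, which has dimension $R-b$.

An $s$-dimensional component of $Y_c$ is a component of $\operatorname{Sing}(c\cdot F)$, hence a cone. If $s>R-b$, it contains a nonzero zero of $F$, contradicting smoothness. Therefore $\operatorname{rk}B\ge n-R+b\ge nb/R$. ∎

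## 3. The dimension estimate

For a system $F$ over $k$ and $m\ge0$, substitution of polynomials gives a map

$$F^{[m]}:k[z]_{\le m}^n\longrightarrow k[z]_{\le dm}^R.$$

More generally, let $C$ be a smooth projective connected curve of genus $g$ over $k$. Let $M$ be a line bundle of degree $\mu\ge0$, and let $F$ have coefficients in $H^0(M)$. For a line bundle $L$ of degree $e$, put $N=L^d\otimes M$. Then $F$ defines a map

$$V(L)=H^0(L)^n\longrightarrow W(L)=H^0(N)^R.$$

Ranks of elements of $W(L)^*$ refer to this map. For an effective divisor $E$ we have $V(L(-E))\subset V(L)$ and $W(L(-E))=H^0(N(-dE))^R\subset W(L)$. By (R2), restricting a functional to $W(L(-E))$ does not increase its rank.

For $P\in C$, let $F_P$ be the system over $k$ obtained by evaluating the coefficients at $P$. Images of varieties are always replaced by their closures.

**Lemma 3.1 (splitting).** *Let $P\in C$ and $m\ge0$, and suppose $H^0(L)\to H^0(L|_{(m+1)P})$ is surjective. Let $A\subset W(L)^*$ be irreducible and closed. Let $A'$ be its image in the dual of $H^0(N(-(dm+1)P))^R$, and $A''$ its image in $W(L(-(m+1)P))^*$. Then*

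$$\operatorname{rk}A\ \ge\ \operatorname{rk}A''+\lambda(F_P^{[m]})\,(\dim A-\dim A').$$

*Proof.* Choose a local coordinate $z$ at $P$ and trivializations of $L$ and $M$ near $P$. Write $w_j\in k^R$ for the coefficient of $z^j$ in $w\in W(L)$. A tuple $\gamma=(\gamma_0,\dots,\gamma_{dm})\in(k^R)^{dm+1}$ defines the functional $w\mapsto\sum\gamma_j\cdot w_j$.

Fix $\alpha\in A$ whose image $\alpha''\in A''$ has rank $\operatorname{rk}A''$. The fibre of $A\to A'$ through $\alpha$ has dimension at least $\dim A-\dim A'$, and its points have the form $\alpha+\gamma$. So there is an irreducible variety $\Gamma$ of tuples with

$$\alpha+\Gamma\subset A,\qquad\dim\Gamma\ge\dim A-\dim A'.$$

Put $\omega_j=d(2m+1)-2j$, which is positive for $0\le j\le dm$. Let $\mathcal B$ be the closure of

$$\{(\tau,(\tau^{\omega_j}\gamma_j)_j):\tau\in k^*,\ \gamma\in\Gamma\}.$$

It is irreducible of dimension $\dim\Gamma+1$ and contains $(0,0)$. So its fibre over $\tau=0$ has a component $B$ of dimension $\dim\Gamma$. We view $B$ in the dual of $k[\zeta]_{\le dm}^R$.

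Choose $u_0,\dots,u_m\in H^0(L)$ with $u_i=z^i+O(z^{i+1})$. For $v(\zeta)=\sum v_i\zeta^i\in k[\zeta]^n_{\le m}$ and $s'\in V(L(-(m+1)P))$, put

$$s=\sum_{i=0}^m\tau^{2m+1-2i}u_iv_i+s'.$$

Then $s=s'+O(\tau)$. On the other hand, substituting $z=\tau^2\zeta$ gives $s=\tau^{2m+1}(v(\zeta)+O(\tau))$. Hence

$$F(s)_j=\tau^{\omega_j}\big(F_P(v(\zeta))_j+O(\tau)\big).$$

The family of forms

$$G_{\tau,\beta}(v,s')=\alpha(F(s))+\sum_{j=0}^{dm}\tau^{-\omega_j}\beta_j\cdot F(s)_j$$

therefore depends polynomially on $(\tau,\beta)$, and

$$G_{0,\beta}(v,s')=\alpha''(F(s'))+\beta\big(F_P^{[m]}(v)\big).$$

On a dense subset of $\mathcal B$, the form $G_{\tau,\beta}$ is obtained from $(\alpha+\gamma)\circ F$, with $\gamma\in\Gamma$, by a linear change of variables. There its rank is at most $\operatorname{rk}A$. By (R1) the same holds on all of $\mathcal B$. Now (R3) gives

$$\operatorname{rk}A\ge\operatorname{rk}\alpha''+\operatorname{rk}B\ge\operatorname{rk}A''+\lambda(F_P^{[m]})\dim B.\qquad∎$$

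The next inequality is the main new ingredient.

**Theorem 3.2.** *In characteristic $0$, every system $F$ of degree $d$ satisfies $\lambda(F^{[m]})\ge\lambda(F)/d$ for all $m\ge0$.*

*Proof.* Put $W=k[z]^R_{\le dm}$, and let $A\subset W^*$ be irreducible and closed. For $P\in k$, let $W^j\subset W$ consist of the tuples divisible by $(z-P)^j$. Let $A^j$ be the image of $A$ in $(W^j)^*$, and put

$$b_j=\dim A^j-\dim A^{j+1}\qquad(0\le j\le dm).$$

Then $\sum b_j=\dim A$. We claim that for general $P$,

$$b_0\le b_1\le\dots\le b_{dm}.\tag{2}$$

For a smooth point $\alpha\in A$ put $\Lambda=(T_\alpha A)^\perp\subset W$. The numbers $\dim(\Lambda\cap W^j)$ take their least values on a dense open set of pairs $(\alpha,P)$. Fix a general $P$, and then a general $\alpha$. By generic smoothness, $\dim A^j=\dim W^j-\dim(\Lambda\cap W^j)$.

The $R$ coordinates on $\Lambda$ are elements $f_1,\dots,f_R$ of $\Lambda^*\otimes k(z)$. Let $U_j$ be the $k(z)$-span of their derivatives of order less than $j$. By the choice of $(\alpha,P)$, the codimension of $\Lambda\cap W^j$ in $\Lambda$ is $\dim U_j$. Consequently

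$$R-b_j=\dim(U_{j+1}/U_j).$$

Differentiation induces a $k(z)$-linear surjection $U_{j+1}/U_j\to U_{j+2}/U_{j+1}$. This proves (2).

The tuples in $k[z]^n_{\le m}$ divisible by $(z-P)^i$ form the space $V(L)$ for a line bundle $L$ of degree $m-i$ on $\mathbb P^1$, and the corresponding space $W(L)$ is $W^{di}$. Lemma 3.1, with its parameter $m$ equal to $0$, gives

$$\operatorname{rk}A^{di}\ge\operatorname{rk}A^{d(i+1)}+\lambda(F)\,b_{di}\qquad(0\le i\le m).$$

Summing and using (2),

$$\operatorname{rk}A\ge\lambda(F)\sum_{i=0}^mb_{di}\ge\frac{\lambda(F)}d\sum_{j=0}^{dm}b_j=\frac{\lambda(F)}d\dim A.\qquad∎$$

We need an estimate in a fixed characteristic and for unbounded degree. Say that a system $F$ with coefficients in $H^0(M)$ satisfies $(E_\theta)$ if there is a constant $c$ such that

$$\dim A\le\theta\operatorname{rk}A+c$$

for every line bundle $L$ and every irreducible closed $A\subset W(L)^*$. A second use of Lemma 3.1 reduces this to a single degree $m$.

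**Proposition 3.3.** *Let $P\in C$ and $m\ge1$, and suppose $\lambda_m=\lambda(F_P^{[m]})>0$. Then $F$ satisfies $(E_\theta)$ with $\theta=(m+1)/(m\lambda_m)$.*

*Proof.* Let $a_i$ and $r_i$ be the dimension and rank of the image of $A$ in $W(L(-iP))^*$. Both sequences are nonincreasing, and $a_i-a_{i+1}\le dR$.

Put $I=e-m-2g$. If $I<0$, then $\dim W(L)$ is bounded and there is nothing to prove. For $0\le i\le I$ we have $H^1(L(-(i+m+1)P))=0$. So Lemma 3.1 applies to $L(-iP)$ and gives

$$r_i-r_{i+m+1}\ge\lambda_m(a_i-a_{i+m}).$$

Summing over $0\le i\le I$, we obtain

$$(m+1)r_0\ge\lambda_m\sum_{j=0}^{m-1}(a_j-a_{I+1+j})\ge m\lambda_m\,(a_0-dRm-a_{I+1}).$$

Finally $a_{I+1}$ is bounded, because $L(-(I+1)P)$ has degree $m+2g-1$. ∎

**Corollary 3.4.** *There is $p_1(n,d,R)$ such that, in characteristic $p\ge p_1$, either hypothesis of Theorem A implies $\lambda(F)>2d$ over $\overline{k(C)}$, and implies $(E_\theta)$ with*

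$$\theta=\frac12-\frac1{8dR+4}.$$

*Proof.* Put $m=4dR$. For fixed $n,d,R,m$, Lemma 2.1 and Theorem 3.2 are first-order statements about algebraically closed fields. By the Lefschetz principle they hold, for all systems at once, in every characteristic $p\ge p_1(n,d,R)$.

Thus $\lambda(F)>2d$. This number is a fraction with denominator at most $R$, so $\lambda(F)\ge2d+1/R$. By constructibility, $\lambda(F_P)=\lambda(F)$ for general $P\in C$. Hence $\lambda_m\ge2+1/(dR)$, and Proposition 3.3 applies with $\theta=(4dR+1)/(8dR+4)$. ∎

## 4. Frequencies of large degree have large rank

The *degree* $\deg\alpha$ of $\alpha\in W(L)^*$ is the least degree of an effective divisor $Z$ such that $\alpha$ vanishes on $H^0(N(-Z))^R$. Such a $Z$ plays the role of a denominator. We need only a crude bound for individual frequencies.

**Lemma 4.1.** *Suppose $F_1,\dots,F_R$ are linearly independent over $k(C)$. There is $c_1=c_1(d,R,g,\mu)$ such that all $\alpha\in W(L)^*$ satisfy*

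$$(d-1)\operatorname{rk}\alpha\ \ge\ \min\Big(\deg\alpha,\ \frac e{dR+1}\Big)-c_1.$$

*Proof.* We first show that

$$(d-1)\operatorname{rk}\alpha\ge\deg\alpha-R\mu\qquad\text{if }\deg\alpha\le e-2g.\tag{3}$$

Choose $v_1,\dots,v_R\in k^n$ such that $\Delta=\det(F(v_1),\dots,F(v_R))\in H^0(M^{\otimes R})$ is nonzero. Let $Z$ realize $\deg\alpha$. Sections of $L$ and of $N$ surject onto their restrictions to $Z$. By (R3), $\operatorname{rk}\alpha$ is a sum of local ranks, one for each point $P$ of $Z$.

If $P$ has multiplicity $j$, the local form on $(k[z]/z^j)^n$ is the coefficient of $z^{j-1}$ in $c\cdot F(s)$, for some $c\in k[[z]]^R$. Minimality of $Z$ gives $c(0)\ne0$. By Cramer's rule, some $c\cdot F(v_i)$ has order $o\le\operatorname{ord}_P\Delta$.

Restrict the local form to $s=uv_i$ with $u\in k[z]/z^j$. The singular locus of the restriction is given by $z^ou^{d-1}\equiv0\bmod z^j$, which has codimension at least $(j-o)/(d-1)$. Applying (R2) and summing over $P$ proves (3).

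Now let $\deg\alpha>e-2g$. Let $e_0$ be the largest integer with

$$e-e_0+1-g>R(de_0+\mu+1-g).$$

Then $e_0=e/(dR+1)+O(1)$. By enlarging $c_1$ we may assume $e_0\ge2g$. Take a line bundle $L_0$ of degree $e_0$. The condition $\alpha(u^dW(L_0))=0$ imposes $\dim W(L_0)$ homogeneous equations on $u\in H^0(L\otimes L_0^{-1})$. There are more unknowns than equations, so there is a solution $u\ne0$.

Write $\operatorname{div}u=P_1+\dots+P_l$, where $l=e-e_0$. Let $\alpha_j$ be the restriction of $\alpha$ to $W(L(-P_1-\dots-P_j))$. Then $\alpha_l=0$, and $\deg\alpha_{j-1}\le\deg\alpha_j+d$ by the definition of degree.

Let $j$ be the first index with $\deg\alpha_j\le e-j-2g$. Then $1\le j\le l$, and

$$\deg\alpha_j\ge\deg\alpha_{j-1}-d>e_0-2g-d.$$

Apply (3) to $\alpha_j$ and use $\operatorname{rk}\alpha\ge\operatorname{rk}\alpha_j$. ∎

## 5. A mean value estimate

Let $\psi$ be a nontrivial additive character of $\mathbb F_q$, where $p\nmid d$. Ranks and degrees are computed over $\overline{\mathbb F}_q$.

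We use Katz's estimate [K1, Theorem 4]; for the constant see also [K2, Theorem 12]. If $G$ is a polynomial of degree at most $d$ in $D$ variables over $\mathbb F_q$, with degree $d$ part $G_d$, then

$$\Big|q^{-D}\sum_{s\in\mathbb F_q^D}\psi(G(s))\Big|\le(4d+5)^D\,q^{-\operatorname{rk}(G_d)/2}.\tag{4}$$

The next lemma sums this bound without any information on the degrees of the loci $\{\operatorname{rk}\alpha\le j\}$.

**Lemma 5.1.** *Let $\Phi:V\to W$ be homogeneous of degree $d$ over $\mathbb F_q$, with $D=\dim V$. Let $\theta\le1/2$, and suppose $\dim A\le\theta\operatorname{rk}A+c$ for all irreducible closed $A\subset W^*\otimes\overline{\mathbb F}_q$. Then for every $\rho$,*

$$\sum_{\alpha\in W^*(\mathbb F_q),\ \operatorname{rk}\alpha\ge\rho}q^{-\operatorname{rk}(\alpha)/2}\le d^D\,q^{\,c-(1/2-\theta)\rho}.$$

*Proof.* The set $\{(\alpha,s):\nabla(\alpha\circ\Phi)(s)=0\}$ is defined by $D$ equations of degree at most $d$. By Bézout's inequality [He], the degrees of its geometric irreducible components $Y$ sum to at most $d^D$.

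Fix $Y$, and let $A$ be its image in $W^*$. Linear projection does not increase degree [He], so $\deg A\le\deg Y$. Sums below run over rational $\alpha$ with $Y_\alpha\neq\emptyset$. We have

$$\sum_\alpha q^{\dim Y_\alpha}\le(\deg Y)\,q^{\dim Y},\qquad\sum_\alpha1\le(\deg Y)\,q^{\dim A}.$$

To see the first inequality, give an irreducible variety the weight $\deg\cdot\,q^{\dim}$. Slice it by the $q$ hyperplanes on which one coordinate of $\alpha$ takes a value in $\mathbb F_q$. Either the variety lies in one of them, or every nonempty slice has dimension one less and no larger total degree. So the total weight of the components does not increase. Repeat this for every coordinate of $\alpha$. The same argument applied to $A$ gives the second inequality.

Since $\dim Y\le\dim A+D-\operatorname{rk}A$, the Cauchy–Schwarz inequality gives

$$\sum_\alpha q^{(\dim Y_\alpha-D)/2}\le(\deg Y)\,q^{\dim A-\operatorname{rk}(A)/2}\le(\deg Y)\,q^{\,c-(1/2-\theta)\operatorname{rk}A}.$$

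Each $\alpha$ has $\operatorname{rk}\alpha=D-\dim Y_\alpha$ for some $Y$. If $\operatorname{rk}\alpha\ge\rho$, then $\operatorname{rk}A\ge\rho$ for that $Y$. Summing over these components proves the lemma. ∎

## 6. The circle method

For a compact open set $\Omega_v\subset K_v^n$, with $\operatorname{vol}\mathcal O_v=1$, put

$$\delta_v(\Omega_v)=\lim_{j\to\infty}q_v^{Rj}\operatorname{vol}\{y\in\Omega_v:F(y)\in\pi_v^j\mathcal O_v^R\}.$$

**Proposition 6.1.** *Let $p>d$, and let $F'$ be the restriction of $F$ to a $K$-subspace of dimension $n'\le n$. Suppose its components are linearly independent. Suppose that, for some $\theta<1/2$, it satisfies $(E_\theta)$ over $\overline{\mathbb F}_q$ for every effective divisor $M$ bounding the poles of its coefficients. Suppose finally that*

$$q^{1/2-\theta}>(4d^2+5d)^{n'(d-1)(dR+1)}.\tag{5}$$

*Then $\mathfrak S(\Omega)$ exists and (1) holds. For $\Omega=\prod\Omega_v$ there is an absolutely convergent product*

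$$\mathfrak S(\Omega)=q^{(n-R)(1-g)}\prod_v\delta_v(\Omega_v).\tag{6}$$

*Proof.* **Step 1: set-up.** Changes of coordinates over $K$ preserve adelic volume. So we may assume that $F'$ is obtained by setting the last $n-n'$ variables to zero.

The set $\Omega$ is a finite disjoint union of cosets of $a\mathcal O^n$, for some idele $a$. The assertions are compatible with disjoint unions and with replacing $(\Omega,t)$ by $(a^{-1}\Omega,at)$. So assume $\Omega=b+\mathcal O^n$. Choose an effective divisor $M$, of degree $\mu$, such that the polynomials $F_i(b+y)$ in $y$ have all coefficients in $\mathcal O(M)$.

Let $|t|=q^e$; we may assume $e\ge2g$. The idele $t$ defines a line bundle $L$ of degree $e$ with $H^0(L)=K\cap t\mathcal O$. Since $H^1(L)=0$, the set $K^n\cap t\Omega$ is a coset $x_0+V(L)$. The map $s\mapsto F(x_0+s)$ is a polynomial map $V(L)\to W(L)$ with degree $d$ part $F(s)$.

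For $\alpha\in W(L)^*$, let $T(\alpha)$ be the average of $\psi(\alpha(F(x)))$ over this coset. Orthogonality and Riemann–Roch give

$$N_\Omega(t)=q^{n(e+1-g)-R(de+\mu+1-g)}\sum_\alpha T(\alpha).\tag{7}$$

**Step 2: minor arcs.** In this step ranks refer to $F'$. Fix the last $n-n'$ coordinates of $x$ and apply (4) to the others. This gives

$$|T(\alpha)|\le(4d+5)^Dq^{-\operatorname{rk}(\alpha)/2},\qquad D=n'(e+1-g).$$

If $\deg\alpha\ge e-2g$, Lemma 4.1 gives $\operatorname{rk}\alpha\ge e/((d-1)(dR+1))-O(1)$. By Lemma 5.1 and (5), there is $\eta\in(0,1]$, independent of $\Omega$, with

$$\sum_{\deg\alpha\ge e-2g}|T(\alpha)|\ll q^{-\eta e}.\tag{8}$$

The implied constant does not depend on $t$.

**Step 3: major arcs.** Let $\chi$ be a character of the compact group $\mathcal O(M)^R$. Its conductor is the least effective divisor $Z$ such that $\chi$ is trivial on $\mathcal O(M-Z)^R$. Put $\deg\chi=\deg Z$. Let $I(\chi)$ be the average of $\chi(F(y))$ over $y\in\Omega$. Define $\alpha_\chi\in W(L)^*$ by $\psi(\alpha_\chi(w))=\chi(t^{-d}w)$.

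We claim that for $m\le e-2g$, the map $\chi\mapsto\alpha_\chi$ is a bijection from characters of degree $m$ to rational functionals of degree $m$.

By Riemann–Roch, $w\mapsto t^{-d}w$ maps $W(L)$ onto $(\mathcal O(M)/\mathcal O(M-Z))^R$ whenever $\deg Z\le2(e-2g)$. Hence $\chi\mapsto\alpha_\chi$ is injective on characters of degree at most $e-2g$.

The same surjectivity holds over $\overline{\mathbb F}_q$. So a functional that factors through two divisors of degree at most $e-2g$ also factors through their greatest common divisor. If $\deg\alpha\le e-2g$, the divisor realizing $\deg\alpha$ is therefore unique, and hence defined over $\mathbb F_q$. Thus $\alpha=\alpha_\chi$ for some $\chi$ with $\deg\chi\le\deg\alpha$. Since $\deg\alpha_\chi\le\deg\chi$ always holds, the claim follows.

If $\chi$ has conductor $Z$, then $\chi(F(y))$ depends only on $y$ modulo $\mathcal O(-Z)^n$. If $\deg Z\le e-2g$, then $H^1(L(-Z))=0$, so the points $x/t$ are equidistributed among these classes in $\Omega$. Hence

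$$T(\alpha_\chi)=I(\chi)\qquad(\deg\chi\le e-2g).\tag{9}$$

**Step 4: the singular series.** There are ideles of every norm $q^e$, since $C$ has a divisor of degree one. Applying (8) and (9) with $e=m+2g$ gives

$$\sum_{\deg\chi=m}|I(\chi)|\ll q^{-\eta m}.$$

So $\sum_\chi I(\chi)$ converges absolutely, and $\sum_\alpha T(\alpha)=\sum_\chi I(\chi)+O(q^{-\eta e})$.

By orthogonality, the sum of $I(\chi)$ over the characters trivial on $\mathcal O(-Z)^R$ equals

$$\frac{\operatorname{vol}(\mathcal O(M))^R}{\operatorname{vol}\Omega}\cdot\frac{\operatorname{vol}\{y\in\Omega:F(y)\in\mathcal O(-Z)^R\}}{\operatorname{vol}(\mathcal O(-Z))^R}.$$

Therefore $\mathfrak S(\Omega)$ exists, and $\sum_\chi I(\chi)=q^{R(\mu+1-g)-n(1-g)}\,\mathfrak S(\Omega)$. Substituting in (7) proves (1).

Finally, $I(\chi)$ is a product over places. The absolutely convergent sum thus factors as an absolutely convergent product, which is (6). ∎

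**Proof of Theorem A.** Apply Proposition 6.1 with $F'=F$. Corollary 3.4 supplies $(E_\theta)$, and $\lambda(F)>0$ gives linear independence. Since $q\ge p$, condition (5) holds once $p$ is large in terms of $n,d,R$. ∎

## 7. Proofs of Corollary B and Theorem D

**Proof of Corollary B.** (1) Suppose given points $x_v\in X(K_v)$ for all $v$, and a finite nonempty set $S$ of places. For $v\in S$, let $\Omega_v$ be a small compact open neighbourhood of a lift of $x_v$ in $K_v^n\setminus\{0\}$. For $v\notin S$, let $\Omega_v=\mathcal O_v^n$.

Each $\Omega_v$ contains a zero at which $F$ is a submersion, so $\delta_v(\Omega_v)>0$. By (6), $\mathfrak S(\Omega)>0$. By (1), for large $|t|$ there is a zero $x\in K^n\cap t\Omega$. The projective point $[x]=[x/t_v]$ is close to $x_v$ for every $v\in S$.

(2) Put $\iota=n-dR$, so $\iota\ge3$. Choose representatives $t$ of the $h_K$ classes of norm $q^e$ in $\mathbf A^\times/K^\times\mathcal O^\times$. A point of height $q^e$ determines one such $t$, together with a zero $x\in K^n$ such that $x/t$ is a primitive integral vector at every place. The vector $x$ is unique up to $\mathbb F_q^\times$.

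By Möbius inversion, the number of these vectors for a given $t$ is

$$\sum_{Z\ge0,\ \deg Z\le e}\mu_K(Z)\big(N_{\mathcal O^n}(t\pi_Z)-1\big),$$

where $\mu_K$ is the Möbius function and $\pi_Z$ is an idele with divisor $Z$. There are $O(q^j)$ effective divisors of degree $j$, and $\iota-\eta>1$. So (1) evaluates this sum as $q^{\iota e}\big(\mathfrak S(\mathcal O^n)/\zeta_K(\iota)+O(q^{-\eta e})\big)$.

(3) Work over $\mathbb F_q(z)$ and lift $x$ to $\hat x\in\mathbb F_q^n$. Based maps correspond to coprime polynomial solutions with leading term $\hat xz^e$. Take $\Omega_\infty=\hat x+z^{-1}\mathcal O_\infty^n$ and $t_\infty=z^e$. At the other places take $\Omega_v=\mathcal O_v^n$ and $t_v=1$. Hensel's lemma and homogeneity give

$$\delta_\infty=q^{-(n-R)},\qquad(1-q_v^{-\iota})\,\delta_v(\mathcal O_v^n)=(q_v-1)\,\#X(\mathbb F_{q_v})\,q_v^{-(n-R)}.$$

Now use (6) and Möbius inversion over the finite places. ∎

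**Proof of Theorem D.** Let $Q_e$ be the zero set of $F^{[e]}$. Each of its components has dimension at least $\nu_e=n(e+1)-R(de+1)$.

Lemma 2.1 and Theorem 3.2 give $\lambda(F^{[e]})\ge n/(dR)>2$. Spread $F$ out over a finitely generated subring of $\mathbb C$. By constructibility, this inequality persists at the closed points of a dense open set, on which we may assume $d!$ is invertible.

At such a point apply (4) and Lemma 5.1, with $\theta=dR/n$, $c=0$ and $\rho=1$. This gives $\#Q_e(\mathbb F_q)=q^{\nu_e}(1+o(1))$ as $\mathbb F_q$ runs through the extensions of the residue field. By the Lang–Weil estimate, the reduction of $Q_e$ has dimension $\nu_e$ and exactly one geometric component of that dimension. It is therefore geometrically irreducible. Dimension and geometric irreducibility are constructible, so the same holds over $\mathbb C$.

The tuples with a common zero on $\mathbb P^1$ form a closed subset of dimension at most $\nu_{e-1}+1<\nu_e$. The space $\operatorname{Mor}_e(\mathbb P^1,X)$ is the quotient of the complement by $\mathbb G_m$. ∎

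## 8. Hypersurfaces

For one form there is a direct argument in characteristic $p$. It uses the classical theory of generic vanishing orders (compare [SV]).

**Proposition 8.1.** *In the setting of §3, let $R=1$ and $p>d$, and let $F$ be smooth over $k(C)$. Put $\kappa=d(p-1)/(p-d)$. Every irreducible closed $A\subset W(L)^*$ satisfies*

$$\dim A\le\frac\kappa n\operatorname{rk}A+\kappa\Big(g+\frac\mu d\Big)+d-1.$$

*Proof.* Let $\Lambda\ne0$ be a space of sections of a line bundle, and let $P$ be a general point. One of the following holds:

- **(a)** vanishing to order $d$ at $P$ imposes $d$ independent conditions on $\Lambda$;
- **(b)** it imposes at least one condition, and forces vanishing to order $p$.

To see this, write a basis of $\Lambda$ as a vector $f$ of rational functions, and differentiate with respect to a separating variable. If $f,f',\dots,f^{(d-1)}$ are independent over $k(C)$, then (a) holds. Otherwise their span is stable under differentiation. It then contains $f^{(i)}$ for all $i<p$, and (b) holds.

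Take a smooth point $\alpha\in A$ and put $\Lambda_0=(T_\alpha A)^\perp$. Choose distinct general points $P_1,P_2,\dots$ successively, and put

$$L_j=L(-P_1-\dots-P_j),\qquad\Lambda_j=\Lambda_0\cap W(L_j).$$

Stop at the first $l$ with $\Lambda_l=0$. Then $T_\alpha A\to W(L_l)^*$ is surjective, so $A\to W(L_l)^*$ is dominant.

Put $h=h^0(L_l)$. Evaluation at $h$ general points identifies $H^0(L_l)$ with $k^h$. The sum of the evaluations at these points is a functional on $W(L_l)$ whose form is a direct sum of $h$ nonsingular forms. Its rank is $nh$. By dominance, (R1) and (R2), we get $\operatorname{rk}A\ge nh$.

The number $\dim W(L_j)-\dim\Lambda_j$ starts at $\dim A$ and ends at $\dim W(L_l)$. It does not decrease at a step of type (a), and decreases by at most $d-1$ at a step of type (b). If there are $b$ steps of type (b), then

$$\dim A\le\dim W(L_l)+(d-1)b.$$

Put $\nu=d(h+g)+\mu$. Since $\deg L_l\le h+g-1$, we have $\dim W(L_l)\le\nu$. If $b\ge1$, a nonzero element of $\Lambda_{l-1}$ is a section of $L_{l-1}^d\otimes M$, a bundle of degree at most $\nu$. This section has at least $b-1$ zeros of order at least $p-d$. So $b\le1+\nu/(p-d)$, and $\dim A\le\kappa\nu/d+d-1$. Now use $h\le\operatorname{rk}(A)/n$. ∎

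**Proof of Theorem C.** Put $n'=2d+1$ in case 1 and $n'=4d+5$ in case 2. By Bertini's theorem, $F$ has a smooth restriction $F'$ to a $K$-subspace of dimension $n'$.

In case 1 we have $\kappa<d+\frac{d-1}{2d-1}<d+\frac12$. Proposition 8.1 gives $(E_\theta)$ with some $\theta<1/2$ depending only on $d$.

In case 2, choose $P$ with $F'_P$ smooth. A nonzero functional $\beta$ on $k[z]_{\le d}$ is nonzero on $\ell^d$ for some $\ell\in k[z]_{\le1}$, since $p>d$. Restricting to $\ell\cdot k^{n'}$ shows $\operatorname{rk}\beta\ge n'$. Hence $\lambda((F'_P)^{[1]})\ge n'/(d+1)$. Proposition 3.3 gives $(E_\theta)$ with $\theta=(2d+2)/(4d+5)$.

In both cases (5) holds for $q\ge q_0(d)$, so Proposition 6.1 applies. The proof of Corollary B used only (1) and (6). ∎

We finish with cohomology. Let $f\in\mathbb C[x_1,\dots,x_n]$ have degree $d\ge3$ and smooth leading form $F$. Put $Y=\{f=0\}$, and fix $x\ne0$ with $F(x)=0$. Let $\mathcal M_e$ be the space of polynomial maps $\mathbb A^1\to Y$ with leading term $xz^e$. Let $\operatorname{PConf}_m$ be the space of $m$ distinct ordered points of $\mathbb A^1$. Cohomology has $\mathbb Q_\ell$ coefficients.

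**Theorem E.** *If $n>2d$, there is a spectral sequence with*

$$E_1^{m,s}=\big(H_c^{s+mn}(\operatorname{PConf}_m)\otimes H_c^{n-1}(Y)^{\otimes m}\otimes\operatorname{sgn}^{n-1}\big)^{S_m}$$

*for $0\le m\le e$, and $E_1^{m,s}=0$ otherwise. Its abutment in degree $i$ is $H_c^{i+2e(n-d)}(\mathcal M_e)$ for all $i>-ce+c'$. Here $c>0$ and $c'$ depend only on $n$ and $d$.*

Browning and Sawin [BS, Theorem 1.1] proved this for $n>2^d(d-1)$.

*Proof.* As in [BS, §2], spreading out reduces us to a finite field, whose characteristic we may take greater than $2d^2$. Take $C=\mathbb P^1$, and let $L$ and $M$ be the line bundles of the divisors $(e-1)\infty$ and $(d-1)\infty$. Then $W=W(L)$ consists of the polynomials of degree less than $de$.

Let $\mathcal S$ be the direct image with compact supports, from $V(L)\times W^*$ to $W^*$, of the Artin–Schreier sheaf of the function $\alpha(f(xz^e+s))$. We use two results of [BS], neither of which needs their bound on $n$:

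- Lemma 2.1 of [BS] gives $H^i_c(\mathcal M_e)\cong H_c^{i+2de}(W^*,\mathcal S)$.
- Proposition 2.5 of [BS] gives the stated spectral sequence, with abutment $H_c^{i+2ne}(\{\deg\alpha\le e\},\mathcal S)$. The set $\{\deg\alpha\le e\}$ is their closed set of major arcs.

By excision, it suffices to show that $H^i_c(\{\deg\alpha>e\},\mathcal S)=0$ for $i>2ne-ce+c'$.

Let $\operatorname{rk}\alpha=j\ge1$. By Bertini's theorem, $\alpha\circ F$ is nonsingular on a general $j$-dimensional subspace of $V(L)$. On each coset of this subspace the compactly supported cohomology is concentrated in degree $j$, by Deligne [De, Lemme 8.5]. The cosets are parametrized by $\mathbb A^{ne-j}$, so the stalk $\mathcal S_\alpha$ vanishes above degree $2ne-j$. This last bound is also clear for $j=0$.

By Proposition 8.1, the stratum of rank $j$ has dimension at most $\theta j+O(1)$, where $\theta<1/2$ depends only on $d$. It therefore contributes only in degrees at most $2ne-(1-2\theta)j+O(1)$. If $\deg\alpha>e$, then $j\ge e/(d^2-1)-O(1)$ by Lemma 4.1. This proves the required vanishing. ∎
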